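\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\overline{\mathbb D}}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}

\begin{document}

\title[Lagrangian self-expanding discs]{On the Existence and Uniqueness of Lagrangian Self-Expanding Discs in $\mathbb C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cone over any Legendrian unknot in $\mathbb S^3$ with Thurston--Bennequin number $-1$ is the asymptotic cone of exactly one Lagrangian self-expanding disc in $\mathbb C^2$, and that this disc is immersed. For an arbitrary Legendrian knot, we show that the existence of such a disc, with branch points allowed, depends only on the Legendrian isotopy class.
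\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Plateau problem at infinity for Lagrangian self-expanders in $\C^2$.

A surface $F:\Sigma\to\C^2$ is a self-expander if
\begin{equation}\label{exp}
\vec H=\tfrac12F^\perp .
\end{equation}
Then $\sqrt\tau F$, $\tau>0$, moves by mean curvature, and its initial value is the asymptotic cone of $F$. A cone $C(\Lambda)$ is Lagrangian when its link $\Lambda\subset\mathbb S^3$ is Legendrian. Lagrangian expanders are the models for continuing Lagrangian mean curvature flow through a conical singularity \cite{BM,J2}, and they arise as blow-downs of translating solutions \cite{NT}. This raises the question of which Lagrangian cones are asymptotic cones of Lagrangian expanders, and whether the cone determines the expander.

The answers known to us concern special cones. Explicit expanders are constructed in \cite{A,JLT,LW}. For a pair of transverse planes, uniqueness is proved in \cite{LN} in $\C^2$ and in \cite{IJO} in higher dimensions. Cones which are gradient graphs are treated in \cite{CCH,CCY} under size or convexity conditions on the Hessian. For hypersurfaces there is a general moduli theory \cite{BW}, but uniqueness fails \cite{ACI}.

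We call $F:\Sigma\to\C^2$ an \emph{expanding disc} if $\Sigma$ is a simply connected open Riemann surface and $F$ is a proper, smooth, branched conformal Lagrangian immersion satisfying \eqref{exp} away from its branch points. It is \emph{asymptotic to} $C(\Lambda)$ if $cF(\Sigma)\to C(\Lambda)$ as $c\to0$, locally smoothly and with multiplicity one in $\C^2\setminus\{0\}$. Discs which differ by a reparametrization are identified. We prove

\begin{thm}\label{main}
Let $\Lambda\subset\mathbb S^3$ be a smooth Legendrian knot which is Legendrian isotopic to the great circle $\mathbb S^3\cap\R^2$. Then there is exactly one expanding disc asymptotic to $C(\Lambda)$. This disc has no branch points.
\end{thm}

By \cite{EF}, the hypothesis says that $\Lambda$ is unknotted with $\operatorname{tb}(\Lambda)=-1$. It is purely topological. It holds for the graph of $Du_0$ whenever $u_0$ is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree two, however large its Hessian. It also holds for cones which are not graphs, and the oscillation of the Lagrangian angle is unrestricted. Each such cone is therefore the initial value of a canonical smooth immersed Lagrangian mean curvature flow. We do not claim that the disc is embedded.

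Our starting point is the method of Chen and Ma \cite{CM2} for Hamiltonian stationary surfaces (see also \cite{CM1} for shrinkers). They couple the equation of a branched conformal map to a Hodge system for the mean curvature form. The coupled system remains elliptic at branch points, and the absence of spheres turns an area bound into smooth compactness. We use a system of this kind both for compactness and for deformation theory.

At an immersed expander the linearized equation is scalar and obeys the maximum principle, as in \cite{LN}. The difficulty is that the discs might branch as $\Lambda$ moves. We show that branching has codimension two, so that generically there is one disc. We then show that a generic branched disc would have to be counted an even number of times, which is impossible.

Several ingredients have precedents. A continuity method for branched minimal Lagrangians in negative K\"ahler--Einstein surfaces appears in \cite{Lee}. The degenerate directions at a branch point are the forced Jacobi fields of \cite{BT}. The even count is an analogue of the multiplicity two of a cuspidal rational curve on a K3 surface \cite{Be}.

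\vspace{.2cm}

For general knots the same argument gives an invariance statement.

\begin{thm}\label{inv}
Let $\Lambda_0,\Lambda_1\subset\mathbb S^3$ be Legendrian isotopic knots. If some expanding disc is asymptotic to $C(\Lambda_0)$, then some expanding disc is asymptotic to $C(\Lambda_1)$. If no disc asymptotic to either cone has a branch point, then the two cones have the same finite number of expanding discs.
\end{thm}

For embedded expanders, no assumption on the genus is needed.

\begin{thm}\label{emb}
Let $\Lambda$ be as in Theorem \ref{main}. There is at most one properly embedded orientable Lagrangian self-expander asymptotic to $C(\Lambda)$.
\end{thm}

Section \ref{back} sets up the first order system and its linearization. Section \ref{est} contains the estimates at infinity and the compactness theorem. Theorem \ref{main} is proved in section \ref{pf}, and Theorems \ref{inv} and \ref{emb} in section \ref{last}.

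\section{Background}\label{back}

\subsection{Lagrangian surfaces}
Let $J$ be multiplication by $i$ on $\C^2$. Put $\omega=\langle J\cdot,\cdot\rangle$ and $\lambda=\frac12\omega(x,\cdot)$, so that $d\lambda=\omega$. For $\theta\in\R$ define
\[
I_\theta(x_1,x_2)=e^{i\theta}(-\bar x_2,\bar x_1),\qquad
\Omega_\theta(v,w)=\omega(v,w)-i\,\omega(I_\theta v,w).
\]
Then $I_\theta$ is an orthogonal complex structure anticommuting with $J$, and $\Omega_\theta$ is a complex symplectic form for $I_\theta$. Multiplication by $e^{i\theta/2}$ carries $(I_0,\Omega_0)$ to $(I_\theta,\Omega_\theta)$. The $I_\theta$-complex lines are the oriented Lagrangian planes of Lagrangian angle $\theta$.

A Lagrangian surface with angle $\theta$ has $\vec H=J\nabla\theta$. Thus \eqref{exp} says that the mean curvature form $\omega(\vec H,\cdot)=-d\theta$ equals $F^*\lambda$. On a simply connected surface $F^*\lambda$ is exact, so $\theta$ lifts to a real function $s$ which is smooth across the branch points. In a conformal coordinate $z=z^1+iz^2$, the equations of an expanding disc are the case $\psi=0$ of
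\begin{equation}\label{sys}
\partial_2F=I_{s+\psi(F)}\,\partial_1F,\qquad ds+F^*\lambda=0 .
\end{equation}
Here $\psi\in C_c^\infty(\C^2)$ is an auxiliary perturbation. The second equation says that $(F,s)$ is Legendrian for the contact form $\vartheta=ds+\lambda$ on $\C^2\times\R$.

Differentiating the first equation shows that $\partial_1F$ solves a linear Cauchy--Riemann equation. By the similarity principle \cite[\S2.3]{MS}, the zeros of $dF$ are isolated and of finite order when $F$ is nonconstant.

Let $p=\{z=0\}$ be a branch point, and suppose $\psi=0$ near $F(p)$. After a rotation by $e^{-is(p)/2}$ we may assume $s(p)=0$. We then use $I_0$ for complex scalar multiplication. For some $k\ge1$, the order of $p$, and some $q\ne0$,
\begin{equation}\label{lead}
\partial_1F=z^kq+O(|z|^{k+1}),\qquad s=O(|z|^{k+1}).
\end{equation}
In particular $\partial_2F-I_0\partial_1F=O(|z|^3)$, so that
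\begin{equation}\label{cusp}
F=F(p)+z^2a+z^3b+O(|z|^4)
\end{equation}
for some vectors $a,b$.

\begin{dfn}
The branch point is an \emph{ordinary cusp} if $\Omega_0(a,b)\ne0$.
\end{dfn}

This condition does not depend on the conformal coordinate.

\subsection{Conical ends}
Let $\Lambda_\sigma$, $\sigma\in[0,1]$, be a Legendrian isotopy, extended smoothly to a slightly larger interval. Write $(r,t)$ for polar coordinates of $y\in\R^2\setminus\{0\}$. We assume that the Lagrangian angle of the cone $r\Lambda_\sigma(t)$ lifts to a real function $\theta_\sigma(t)$. This is necessary for an expanding disc to exist, and it holds for the great circle.

By the dilation equivariant Lagrangian neighbourhood theorem \cite{J1}, there are $\delta>0$ and symplectic embeddings
\[
\Phi_\sigma:\{(y,\eta):|\eta|<\delta r\}\to\C^2,\qquad
\Phi_\sigma(y,0)=r\Lambda_\sigma(t),
\]
which depend smoothly on $\sigma$ and satisfy $\Phi_\sigma(cy,c\eta)=c\,\Phi_\sigma(y,\eta)$ for $c>0$. Equivariance gives $\Phi_\sigma^*\lambda=\frac12d(y\cdot\eta)-\eta\cdot dy$. Therefore
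\[
\widehat\Phi_\sigma(y,\eta,v)=\big(\Phi_\sigma(y,\eta),\,v-\tfrac12y\cdot\eta\big)
\quad\text{satisfies}\quad
\widehat\Phi_\sigma^*\vartheta=dv-\eta\cdot dy .
\]

By the \emph{graph of $u$} we mean the Legendrian surface $\widehat\Phi_\sigma(y,Du,u)$. Its projection to $\C^2$ has Lagrangian angle $\Theta_\sigma(t,Du/r,D^2u)$, where $\Theta_\sigma$ is smooth, is elliptic in its last argument, and has $\Theta_\sigma(t,0,0)=\theta_\sigma(t)$. The condition that this angle equals $s$ is
\begin{equation}\label{ext}
\Theta_\sigma(t,Du/r,D^2u)+\tfrac12y\cdot Du-u=0 .
\end{equation}
We fix $\delta$ small, depending only on the isotopy.

\subsection{The linearized equation}
Let $(\dot F,\dot s,\dot\psi)$ solve the linearization of \eqref{sys}. Its \emph{potential} is the smooth function
\[
f=\dot s+\lambda(\dot F).
\]
For a variation of graphs with $\sigma$ fixed, $f=\dot u$. By Cartan's formula,
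\begin{equation}\label{df}
df=-\omega(\dot F,dF).
\end{equation}
Thus $\dot F^\perp=J\nabla f$ at immersed points. This normal variation changes the angle by $\Delta f$, changes $s$ by $f-\frac12\langle F,\nabla f\rangle$, and changes $\psi(F)$ by $\dot\psi(F)-\langle JD\psi,\nabla f\rangle$. Hence
\begin{equation}\label{L}
Lf:=\big(\Delta f+\langle\tfrac12F+JD\psi,\nabla f\rangle-f\big)\,dA=\dot\psi(F)\,dA .
\end{equation}
In a conformal coordinate, $L$ is the flat Laplacian plus lower order terms with smooth coefficients, and its zeroth order coefficient is $-|\partial_1F|^2\le0$. So $L$ is elliptic, and \eqref{df} and \eqref{L} hold, across the branch points.

\section{Estimates at Infinity and Compactness}\label{est}

We first show that the ends of all expanding discs are controlled by the cone.

\begin{lem}\label{ends}
There are constants $R$ and $C_l$, depending only on the isotopy, with the following property. Let $F$ be an expanding disc asymptotic to $C(\Lambda_\sigma)$. After adding a multiple of $2\pi$ to $s$, the set $\{|F|\ge R\}$ lies in a region which $(F,s)$ maps diffeomorphically onto the graph of a solution $u$ of \eqref{ext} on $\{r\ge R/2\}$. Moreover
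\begin{equation}\label{decay}
|Du|\le\tfrac12\delta r,\qquad |D^2u|\le\tfrac12\delta,\qquad
|D^l(u-\theta_\sigma)|\le C_l\,r^{-2-l}.
\end{equation}
Conversely, the graph of a bounded solution of \eqref{ext} on an exterior domain, with $|Du|<\delta r$ and $|D^2u|<\delta$, is asymptotic to $C(\Lambda_\sigma)$.
\end{lem}

\begin{proof}
The surfaces $\sqrt\tau F$ form an integral Brakke flow without loss of mass, starting from the cone. By Huisken's monotonicity formula, their area ratios are bounded in terms of the cone.

We use the pseudolocality theorem \cite[Theorem 1.5]{INS}. It states that a flow with bounded area ratios, which is initially a graph of sufficiently small slope in a cylinder, remains a graph of prescribed small slope in a smaller cylinder for a definite time. Its proof applies to our flow. Indeed, monotonicity makes the Gaussian density ratios close to one in the smaller cylinder. This excludes branch points, where the density is at least two, and White's theorem \cite{W} then applies.

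We obtain a uniform $\tau_0>0$ such that for $\tau\le\tau_0$ the flow is, near the annulus $\{\frac14\le|x|\le4\}$, a single graph over the cone with $C^1$ norm as small as we please. After rescaling, this gives $u$ and the first two bounds in \eqref{decay}. The function $u$ is single valued because it is the $v$-coordinate of $(F,s)$.

The function $U(y,\tau)=\tau u(y/\sqrt\tau)$ solves
\[
\partial_\tau U=\Theta_\sigma(t,DU/r,D^2U),\qquad U(\cdot,0)=0 .
\]
Its first derivatives in $y$ solve linear parabolic equations with bounded right sides and zero initial values. The leading coefficients of these equations are within $C\delta$ of fixed smooth ones. The $L^p$ estimates, followed by the Schauder estimates, bound all derivatives of $U$ on $\{\frac12\le r\le2\}\times[0,\tau_0]$. Since $\partial_\tau U(\cdot,0)=\theta_\sigma$, we get
\[
u(y)=r^2U(y/r,r^{-2})=\theta_\sigma(t)+r^{-2}V(t,r^{-2}),
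\]
where all derivatives of $V$ are uniformly bounded. This proves \eqref{decay}. The same parabolic estimates prove the converse.
\end{proof}

Fix this $R$ and some $\beta\in(0,1)$. Put $E=\{r\ge3R\}$ and
\[
X=\{u\in C^{2,\beta}(E):\ y\cdot Du\in C^{0,\beta}(E)\},
\]
where the H\"older norms are the usual unweighted ones. The left side of \eqref{ext} is a smooth map from an open subset of $X$ to $C^{0,\beta}(E)$. Its linearization has the form
\[
L_E=a^{ij}D_{ij}+b\cdot D+\tfrac12y\cdot D-1,
\]
with $a^{ij},b\in C^{0,\beta}(E)$ and $a^{ij}$ uniformly elliptic.

\begin{lem}\label{dir}
The map $w\mapsto(L_Ew,w|_{\partial E})$ is an isomorphism from $X$ onto $C^{0,\beta}(E)\times C^{2,\beta}(\partial E)$.
\end{lem}

\begin{proof}
For large $r$ we have $L_Er<0$. The maximum principle therefore holds for bounded functions, and gives
\[
\sup|w|\le\sup|L_Ew|+\sup_{\partial E}|w| .
\]
This proves injectivity. Solving on an exhaustion of $E$ gives a bounded solution $w$ for any data, and the elliptic Schauder estimates control it near $\partial E$.

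Away from $\partial E$, put $W(y,\tau)=\tau w(y/\sqrt\tau)$ for $\tau\in[\frac12,1]$. Then
\[
\partial_\tau W-a^{ij}(y/\sqrt\tau)D_{ij}W-\tau^{-1/2}b(y/\sqrt\tau)\cdot DW=-(L_Ew)(y/\sqrt\tau).
\]
The coefficients and the right side are bounded in $C^{0,\beta}$ with respect to $y$, uniformly in $\tau$. Brandt's interior estimate \cite{Br}, which requires H\"older continuity only in space, bounds $W(\cdot,1)=w$ in $C^{2,\beta}$ on every unit ball. The equation then bounds $y\cdot Dw$ in $C^{0,\beta}$.
\end{proof}

We record an expanding disc as a triple $(F,s,u)$. Here $u\in X$ is given by Lemma \ref{ends}. Removing the graph over $\{r>4R\}$ leaves a compact disc. We parametrize it conformally by the closed unit disc $\D$, so that $e^{2\pi il/3}$ lies over $t=2\pi l/3$ for $l=0,1,2$. The resulting map is $(F,s):\D\to\C^2\times\R$.

\begin{prop}\label{cpt}
The set of all $(F,s,u,\sigma)$, where $\sigma\in[0,1]$ and $(F,s,u)$ is an expanding disc asymptotic to $C(\Lambda_\sigma)$, is compact in $C^\infty(\D)\times X\times[0,1]$.
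\end{prop}

\begin{proof}
Take a sequence, and pass to subsequences freely. By \eqref{decay}, $u_n$ converges in $X$, and smoothly on compact subsets of $\{r>R/2\}$.

In particular the induced conformal structures on the annulus $\{2R\le r\le4R\}$ converge smoothly. The inverses of the parametrizations embed this annulus conformally in $\D$, and they extend by reflection across $r=4R$. Univalent maps which take three distinct fixed values at three fixed points form a normal family with univalent limits. Hence $F_n$ converges smoothly near $\partial\D$.

Equation \eqref{exp} gives
\begin{equation}\label{sub}
\Delta|F|^2=4+|F^\perp|^2 .
\end{equation}
The maximum principle bounds $|F_n|$, and the divergence theorem bounds the area of $F_n|_{\D}$. Also, $F_n$ is a conformal harmonic map for the metric $e^{|x|^2/4}|dx|^2$.

Suppose that $\max|dF_n|\to\infty$. Rescaling at the maximum points produces a nonconstant weakly conformal harmonic map of finite energy on $\C$. It extends to $\mathbb S^2$ by \cite{SU}, contradicting \eqref{sub}. So $dF_n$ is bounded, and $F_n$ converges smoothly on $\D$ by elliptic regularity. The second equation of \eqref{sys} then gives the convergence of $s_n$. The limit solves \eqref{sys} and satisfies \eqref{decay}, so it is an expanding disc asymptotic to the limit cone.
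\end{proof}

\section{Counting Expanding Discs: Proof of Theorem \ref{main}}\label{pf}

Steps 1--4 below, and the definition of the number $n$ in Step 5, apply to any isotopy as in section \ref{back}.

Let $\Psi$ be a finite dimensional space of smooth functions compactly supported in the shell $\{R<|x|<2R\}$. It will be chosen in Step 4. Let $\M$ be the set of all
\[
m=(F,s,u,\sigma,\psi)\in C^{10,\beta}(\D)\times X\times\R\times\Psi
\]
with the following properties:
\begin{enumerate}
\item $(F,s)$ solves \eqref{sys} on $\D$;
\item $u$ solves \eqref{ext}, with $\sup|Du|/r<\delta$ and $\sup|D^2u|<\delta$;
\item $(F,s)$ maps a collar of $\partial\D$ diffeomorphically onto the graph of $u$ over $\{3R\le r\le4R\}$, with the three point normalization of section \ref{est}.
\end{enumerate}
The two pieces glue to a surface $\Sigma$. Put $\pi(m)=(\sigma,\psi)$. By Lemma \ref{ends}, $\pi^{-1}(\sigma,0)$ is the set of expanding discs asymptotic to $C(\Lambda_\sigma)$. By Proposition \ref{cpt},
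\[
\M_0=\pi^{-1}([0,1]\times\{0\})
\]
is compact. For $m$ near $\M_0$, every function in $\Psi$ vanishes near the images of the branch points.

\vspace{.2cm}

\noindent{\bf Step 1} - {\it A Fredholm problem}. We describe $\M$ near one of its points by matching the interior and exterior problems on their overlap, as in the Schwarz alternating method.

For $(F,s)$ near the given map, write $\widehat\Phi_\sigma^{-1}(F,s)=(y,\eta,v)$ near the collar. There $y$ is a diffeomorphism. Let $g$ be the restriction of $v\circ y^{-1}$ to $\{r=3R\}$. By Lemma \ref{dir} and the implicit function theorem, \eqref{ext} has a unique nearby solution $u$ with boundary value $g$.

Add an unknown real number $\kappa$ near $0$, and consider the equations
\begin{align}
\partial_2F&=\big(\cos\kappa\,I_{s+\psi(F)}+\sin\kappa\,J\big)\partial_1F&&\text{in }\D,\label{e1}\\
d^*(ds+F^*\lambda)&=0&&\text{in }\D,\label{e2}\\
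r=4R,\quad \eta(\partial_t)&=\partial_tu(4R,t),\quad v=u(4R,t)&&\text{on }\partial\D,\label{e3}
\end{align}
together with the three point normalization. The operator $d^*$ is that of the flat metric.

The map $(F,s,\sigma)\mapsto g$ is of class $C^4$ from $C^{10,\beta}$ to $C^{2,\beta}$. By interior estimates, $u(4R,\cdot)$ depends smoothly on $(g,\sigma)$ in every $C^l$ norm. So these equations define a $C^4$ map of Banach spaces, in which the dependence through $g$ has compact derivative.

\emph{The zero set is $\M$.} By \eqref{e3}, the form $\zeta=ds+F^*\lambda$ vanishes on vectors tangent to $\partial\D$. By \eqref{e1}, $d\zeta=F^*\omega=\sin\kappa\,dA$. Stokes' theorem forces $\kappa=0$. Now $\zeta$ is closed and coclosed with zero tangential boundary values, so $\zeta=0$. Thus $(F,s)$ solves \eqref{sys}, and on the collar it is the graph of a solution of \eqref{ext}. This solution agrees with $u$ on both boundary circles, and hence on the whole collar by the maximum principle. The converse is clear.

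\emph{For fixed $(\sigma,\psi)$ the linearization is Fredholm of index zero.} Up to compact terms it is triangular. One diagonal block is the Dirichlet Laplacian on $\dot s$, which has index $0$. The other is a Cauchy--Riemann operator on $\dot F$, with boundary condition given by the first two equations of \eqref{e3}.

Let $e$ be the unit tangent of the boundary curve, and write $I=I_s$. The boundary plane is Lagrangian, contains $e$, and differs from the tangent plane of the surface. It is therefore spanned by $e$ and $c_1Ie+c_2JIe$, with $c_2\ne0$. Since
\[
\Omega_s(e,c_1Ie+c_2JIe)=-ic_2,
\]
the boundary condition is totally real of Maslov index $0$. By the Riemann--Roch theorem \cite[Theorem C.1.10]{MS}, this block has index $2$. The unknown $\kappa$ adds $1$, and the normalization subtracts $3$.

\vspace{.2cm}

\noindent{\bf Step 2} - {\it The kernel}. Let $T$ be the kernel of the linearization at $m$, with $\sigma$ fixed and $\dot\psi\in\Psi$ free. Let $K\subset T$ be the subspace where $\dot\psi=0$.

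The argument identifying the zero set applies equally to the linearized equations. It shows that an element of $T$ has $\dot\kappa=0$ and solves the linearization of \eqref{sys}, and that its potential agrees with $\dot u$ on the collar. We obtain a bounded solution $f$ of \eqref{L} on all of $\Sigma$.

For every compactly supported smooth $2$-form $h$ on $\Sigma$, there is a unique bounded solution $f=Gh$ of $Lf=h$. For uniqueness, the barrier $r$ shows that a positive supremum of a bounded solution of $Lf=0$ is attained, and the strong maximum principle rules this out. For existence, first solve on a large disc and cut off. This reduces us to the case where $h$ is supported away from the branch points. Then solve on an exhaustion, using constants as barriers. Thus the potential of an element of $T$ is
\[
f_{\dot\psi}:=G\big(\dot\psi(F)\,dA\big).
\]
By uniqueness and elliptic estimates, it depends continuously on $m$.

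Let $p_i$ be the branch points, $k_i$ their orders, and $B=\sum k_i$. By \eqref{df}, every element of $T$ satisfies
\begin{equation}\label{cond}
\partial_z^{\,l}f_{\dot\psi}(p_i)=0,\qquad 1\le l\le k_i .
\end{equation}
These are $2B$ real linear conditions on $\dot\psi$.

An element of $K$ has $f=0$. Hence $(\dot F,\dot s)=(dF(Y),ds(Y))$ for a vector field $Y$ on $\D\setminus\{p_i\}$. This field is holomorphic, because the conformal structure is fixed. Since $\dot F$ is bounded, $Y$ has a pole of order at most $k_i$ at $p_i$. It is tangent to $\partial\D$ and vanishes at the three marked points, so it is zero if it has no poles. Therefore
\begin{equation}\label{K}
\text{an element of $K$ is determined by the polar parts of $Y$,}
\end{equation}
and $\dim K\le2B$. In particular, if $m$ is immersed, then the linearization with fixed parameters is invertible, and $\pi$ is a local diffeomorphism at $m$.

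\vspace{.2cm}

\noindent{\bf Step 3} - {\it Prescribing jets at the branch points}. Let $m\in\M_0$ be branched, and put $N=4+\max k_i$. We begin with a Runge type statement, proved by the duality argument of Lax and Malgrange.

\emph{Any $N$-jets at the points $p_i$ which satisfy $Lf=O(|z|^{N-1})$ are the jets of $f_{\dot\psi}$, for some $\dot\psi$ compactly supported in the shell.}

Let $\ell$ be a linear functional on the $N$-jets which annihilates every $f_{\dot\psi}$. The distribution $w=\ell\circ G$ satisfies $L^*w=\ell$. By Lemma \ref{ends}, $F$ embeds the preimage of the shell. So $\dot\psi(F)$ is an arbitrary test function on this preimage, and $w$ vanishes there. By unique continuation, $w$ is supported at the points $p_i$. Since $L$ is elliptic of second order, $w$ has order at most $N-2$. Hence $\ell(f)=w(Lf)=0$ for the jets in question. This proves the statement.

For $1\le j\le N$ and $c\in\C$, such a jet exists with leading term $\operatorname{Re}(cz^j)$ at one branch point and zero at the others. Its higher terms are found recursively, since the Laplacian is surjective on polynomials. Choose $\Psi$ so that all these jets are realized.

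The conditions \eqref{cond} are then independent on $\Psi$. Together with \eqref{K}, this gives
\[
\dim T\le(\dim\Psi-2B)+2B=\dim\Psi .
\]
But $\dim\Psi$ is the index of the linearization with $\dot\psi$ free. Thus equality holds, and we conclude:
\begin{enumerate}
\item[(a)] the linearization with $\sigma$ fixed and $\dot\psi$ free is surjective;
\item[(b)] every $\dot\psi\in\Psi$ satisfying \eqref{cond} comes from an element of $T$;
\item[(c)] all polar parts occur in \eqref{K}.
\end{enumerate}

Now fix a branch point $p$ of order $k$, with the notation of \eqref{lead}. Call a variation near $p$ \emph{admissible} if it is the sum of an element of $T$ and $(dF(Y),ds(Y))$, where $Y$ is a holomorphic polynomial vector field of degree at most $3$. We claim:

\emph{For $l=1,2,3$ and every vector $w$, there is an admissible variation with $\dot F=z^lw+O(|z|^{l+1})$ and $\dot s(p)=0$.}

Suppose that an admissible variation has $\dot F,f=O(|z|^j)$ for some $j\ge0$. Then $\dot s=O(|z|^j)$. By \eqref{lead} and the linearization of \eqref{sys},
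\[
\partial_2\dot F-I_0\partial_1\dot F=O(|z|^{j+k}).
\]
Hence $\dot F=z^jw+O(|z|^{j+1})$ for some $w$, and \eqref{df} gives
\begin{equation}\label{tri}
df=-\operatorname{Re}\big(\Omega_0(w,q)\,z^{j+k}dz\big)+O(|z|^{j+k+1}).
\end{equation}
For $0\le j\le3$, every leading term $z^jw$ with $w\in\C q$ is attained by an admissible variation with $f=0$. For $j<k$ this follows from (c), and for $j\ge k$ one takes $Y$ to be a multiple of $z^{j-k}\partial_z$.

Next use (b) to choose an element of $T$ whose potential has leading term $\operatorname{Re}(cz^{l+k+1})$ at $p$. As long as $\dot F$ vanishes to an order $j<l$, its leading coefficient lies in $\C q$ by \eqref{tri}. It can then be removed by subtracting a variation with $f=0$. After finitely many subtractions, $\dot F=z^lw+O(|z|^{l+1})$, with $\Omega_0(w,q)=-(l+k+1)c$. Since $c$ is arbitrary, and multiples of $q$ are already attained, the claim follows.

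\vspace{.2cm}

\noindent{\bf Step 4} - {\it The branched locus}. For $p$ in the open disc and small $c\in\C^3$, put
\[
\phi(z)=p+z+c_1z+c_2z^2+c_3z^3,\qquad
\mathcal J_l(m,p,c)=e^{-is(p)/2}\,\partial_1^{\,l}(F\circ\phi)(0).
\]
Let $m\in\M_0$, and choose $\Psi$ as in Step 3. At every branch point $p$ of $m$ we have:
\begin{enumerate}
\item[(d)] with $\sigma$ fixed, $(\mathcal J_1,\mathcal J_2,\mathcal J_3)$ is a submersion at $(m,p,0)$;
\item[(e)] $df_{\dot\psi}(p)\ne0$ for some $\dot\psi\in\Psi$.
\end{enumerate}
Indeed, (d) is the claim in Step 3, and (e) follows from the Runge statement.

Properties (a), (d) and (e) persist when $\Psi$ is enlarged and when $m$ is perturbed. Property (a) holds at immersed points by Step 2. Since $\M_0$ is compact, we can fix one space $\Psi$ for which all three hold near $\M_0$. Put $d=\dim\Psi$. Near $\M_0$, the space $\M$ is then a $C^4$ manifold of dimension $d+1$, and its slices $\{\sigma=\text{const}\}$ are manifolds of dimension $d$.

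Take a relatively compact neighbourhood of $\M_0$ on which these properties hold. The image of its boundary is a compact set disjoint from $[0,1]\times\{0\}$. It therefore misses
\[
P=(-\epsilon,1+\epsilon)\times\{|\psi|<\epsilon\}
\]
for small $\epsilon$. Let $\U$ be the part of the neighbourhood lying over $P$. Then $\pi:\U\to P$ is proper.

Let $Z=\{(m,p):m\in\U,\ dF(p)=0\}$. Along $Z$ the derivative of $\mathcal J_1$ with respect to $c$ vanishes. So (d) implies that $\partial_1F$ is transverse to zero as a function of $(m,p)$. Thus $Z$ is a manifold of dimension $d-1$, and its slices $Z_\sigma$ are manifolds of dimension $d-2$.

By (d) again, $(\mathcal J_2,\mathcal J_3)$ is a submersion on $Z_\sigma\times\{c\}$ near $c=0$, where $c$ is now allowed to vary. The ordinary cusps are the points where $\Omega_0(\mathcal J_2,\mathcal J_3)\ne0$, and this condition is independent of $c$. By Fubini's theorem,
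\begin{equation}\label{gen}
\text{almost every point of $Z_\sigma$ is an ordinary cusp.}
\end{equation}

\vspace{.2cm}

\noindent{\bf Step 5} - {\it The generic count}. Let $\mathcal B\subset\U$ be the closed set of branched solutions. It is the projection of $Z$. Since $\pi$ is proper, $\pi(\mathcal B)$ is closed in $P$, and its $d$-dimensional Hausdorff measure is zero. As $\dim P=d+1$, the set $P\setminus\pi(\mathcal B)$ is open, dense and connected.

Over this set $\pi$ is a proper local diffeomorphism. It is therefore a covering, with a finite number $n\ge0$ of sheets. By properness and density,
\begin{equation}\label{onto}
\pi:\U\to P\ \text{ is surjective if } n\ge1 .
\end{equation}
Since $\pi$ is a local diffeomorphism at immersed points,
\begin{equation}\label{most}
\text{each fibre of $\pi$ in $\U$ contains at most $n$ immersed solutions.}
\end{equation}

Now let $\Lambda_0=\mathbb S^3\cap\R^2$ and $\Lambda_1=\Lambda$. Let $F$ be an expanding disc asymptotic to $\R^2$. By \eqref{exp}, each component $h$ of $\operatorname{Im}F$ satisfies
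\[
\Delta h+\tfrac12\langle F,\nabla h\rangle-\tfrac12h=0 .
\]
By \eqref{decay}, $h$ tends to zero at infinity. The maximum principle gives $h=0$. So $F$ is a proper conformal map of degree one onto $\R^2$, and hence a diffeomorphism.

The fibre over $(0,0)$ thus consists of a single immersed solution, and $n=1$. By \eqref{onto}, there is an expanding disc asymptotic to $C(\Lambda)$. By \eqref{most}, at most one such disc is immersed. It remains to show that none is branched.

\vspace{.2cm}

\noindent{\bf Step 6} - {\it Excluding branch points}. Work in the slice $\sigma=1$, and regard $\pi$ as a map from a $d$-manifold $\U_1$ to $\Psi$. Suppose that $Z_1\ne\emptyset$.

At an ordinary cusp, the differential of $\partial_1F$ with respect to $z$ is injective. So the projection $Z_1\to\U_1$ is an immersion there. By \eqref{gen}, the ordinary cusps project to a set of positive $(d-2)$-dimensional measure, while the other branch points project to a set of measure zero. We can therefore choose a branched $m\in\U_1$ all of whose branch points are ordinary cusps.

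By (e) and \eqref{cond}, $d\pi$ is not surjective at $m$. Hence its kernel $K$ is nonzero. Split $\Psi$ linearly into the image of $d\pi$ and a complement $K'$, so that $\dim K'=\dim K$. After translating $\Psi$, there are coordinates $(\xi,\chi)$ centred at $m$, with $\chi\in K$, in which
\[
\pi(\xi,\chi)=(\xi,h(\xi,\chi)),\qquad h(0,\chi)=Q(\chi)+O(|\chi|^3).
\]
Here $Q:K\to K'$ is a homogeneous quadratic map.

\emph{We claim that $Q(\chi)\ne0$ for $\chi\ne0$.} Consider the path $\varepsilon\mapsto(0,\varepsilon\chi)$ in $\U_1$, and let $f_\varepsilon$ be the potential of its velocity. Then $f_0=0$. Suppose that $Q(\chi)=0$. Then the first two derivatives of $\psi$ along the path vanish at $\varepsilon=0$. Differentiating \eqref{L} shows that $f'=\partial_\varepsilon f_\varepsilon|_{\varepsilon=0}$ is a bounded solution of $Lf'=0$. So $f'=0$.

On the other hand, by \eqref{K}, the initial velocity is $\dot F=dF(Y)$, where at some cusp $p$
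\[
Y=\Big(\frac{\mu}{z}+\nu+O(|z|)\Big)\partial_z,\qquad\mu\ne0 .
\]
By \eqref{cusp}, and because $I_s=I_0+O(|z|^2)$,
\[
\dot F=2\mu a+(3\mu b+2\nu a)z+O(|z|^2).
\]
Differentiate \eqref{df} along the path, and use $dF(p)=0$. This gives
\[
df'(p)=-\omega(\dot F,d\dot F)(p)=-6\operatorname{Re}\big(\mu^2\,\Omega_0(a,b)\,dz\big)\ne0 .
\]
This contradiction proves the claim.

It follows that $m$ is isolated in its fibre, and that the local degree of $\pi$ at $m$ agrees modulo $2$ with the degree of $Q/|Q|$ on the unit sphere of $K$. This degree is even, since $Q(-\chi)=Q(\chi)$. So there are neighbourhoods $\mathcal V$ of $m$ and $\mathcal W$ of $\pi(m)$ such that every regular value in $\mathcal W$ has an even number of preimages in $\mathcal V$.

The set $\pi(\mathcal B\cap\U_1)$ has measure zero in $\Psi$. A value in $\mathcal W$ outside this set is regular, and has at most one preimage by \eqref{most}. It therefore has no preimage in $\mathcal V$. But immersed solutions are dense in $\U_1$, because $\dim Z_1=d-2$, and $\pi$ is open at each of them. So $\pi(\mathcal V)\cap\mathcal W$ contains a nonempty open set. This is a contradiction.

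Hence $Z_1=\emptyset$, and Theorem \ref{main} is proved. \qed

\section{General Knots and Embedded Expanders}\label{last}

\begin{proof}[Proof of Theorem \ref{inv}]
If the Lagrangian angle of the cones has no real lift, then neither cone has an expanding disc. Otherwise, apply Steps 1--5 to an isotopy from $\Lambda_0$ to $\Lambda_1$.

Suppose that $C(\Lambda_0)$ has an expanding disc, so that $\U\ne\emptyset$. Immersed solutions are dense in $\U$, since $Z$ has dimension $\dim\U-2$. So $\U$ contains an immersed solution, and $n\ge1$ by \eqref{most}. By \eqref{onto}, the fibre over $(1,0)$ is nonempty.

If neither cone has a branched disc, then $(0,0)$ and $(1,0)$ lie outside $\pi(\mathcal B)$. Both fibres then have exactly $n$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{emb}]
Let $S$ be a properly embedded orientable Lagrangian expander asymptotic to $C(\Lambda)$. It has finite topology and one end. By \eqref{sub} it has no compact component, so it is connected.

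Near infinity, $S$ is the image under $\Phi_1$ of the graph of a closed $1$-form. The boundary of a large compact part of $S$ has zero integral of $\lambda$, by Stokes' theorem. Hence this form is $du$ for some function $u$, and $|D^lu|=o(r^{2-l})$ for $l=0,1,2$. Cutting off $u$ at a large radius turns $S$ into an embedded Lagrangian surface which coincides with the cone outside a ball.

By \cite{Ch}, an oriented embedded Lagrangian filling of $\Lambda$ of genus $g$ satisfies $\operatorname{tb}(\Lambda)=2g-1$. Since $\operatorname{tb}(\Lambda)=-1$, we get $g=0$. Thus $S$ is an expanding disc, and it is the one given by Theorem \ref{main}.
\end{proof}

\end{document}
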